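\documentclass[aps,onecolumn]{revtex4}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand{\ii}{{\rm i}}
\newcommand{\ee}{{\rm e}}
\newcommand{\q}{\mathbf{q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\diag}{\mathrm{diag}}

\begin{document}

\title{Continuous Darboux transformation and the Cauchy problem for N-component nonlinear Schr\"odinger equations with mixed signs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the uniform Darboux transformation of the $N$-component NLS equations by replacing its finite sum with a contour integral. For any mixture of focusing and defocusing components, the new transformation takes any bounded smooth seed to the solution with any prescribed bounded smooth initial value. Its linear integral equation is uniquely solvable at every point of the $(x,t)$-plane. The proof rests on a vanishing lemma for mixed signs, where both natural Hermitian forms are indefinite. As an application, the Cauchy problem is solved globally on plane-wave backgrounds with arbitrary wavenumbers and for large perturbations of multi-dark solitons. No decay rate or spectral assumption is needed. For the matrix equation, global existence holds exactly when one of the two sign matrices is definite.
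\end{abstract}

\maketitle

\section{Introduction}

Coupled nonlinear Schr\"odinger (NLS) equations describe multi-mode light in fibers and mixtures of Bose--Einstein condensates. The integrable model, which goes back to Manakov \cite{Manakov}, is
\begin{equation}\label{nls}
\ii\q_t+\tfrac12\q_{xx}-\q\q^{\dag}S\q=0,\qquad S=\diag(s_1,\dots,s_N),\quad s_l=\pm1 .
\end{equation}
It is focusing if $S=-I$, defocusing if $S=I$, and mixed otherwise. Its dark solitons live on plane waves whose components may have different wavenumbers. They have been constructed by algebro-geometric, bilinear and Darboux methods \cite{DMKM,OWY,Kalla,Tsuchida}.

In 2013, Ling, Zhao and Guo \cite{LZG} put the Darboux transformations (DT) with real and nonreal spectral parameters into one binary form,
\begin{equation}\label{sum}
\Phi[\nu]=\Phi-\sum_{j=1}^{\nu}\mathbf{s}_j\,\Omega(\Phi_j,\Phi),
\end{equation}
and derived the multi-dark solitons from it. They also pointed out that inverse scattering on a general background is open, and suggested the DT as a way to handle at least its discrete spectrum.

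The inverse scattering transforms in \cite{PAB,PBT,KBK,BKP} assume equal signs and a common wavenumber. The difficulty caused by different wavenumbers is discussed in \cite{Tsuchida}. More is known for the scalar equation. Bilman and Miller \cite{BM} removed the spectral assumptions on a constant background. In 2026, global solutions with non-decaying data were constructed by Kotani, Wang, Xu and Zhang \cite{KWXZ} and, in the defocusing case, by Klaus \cite{Klaus}.

Mixed signs bring an obstacle that has no scalar counterpart. In the focusing case the Lax pair preserves the positive form $\diag(1,-S)$, and solvability of the inverse problem follows from Zhou's vanishing lemma \cite{Zhou}. In the defocusing case the Lax operator is self-adjoint for the positive form $\diag(1,S)$. In the mixed case neither form is positive. We overcome this by using their sum $\diag(2,0)$, which does not depend on $S$. This is the Lax pair version of regarding \eqref{nls} as a scalar Schr\"odinger equation with a real self-consistent potential, a viewpoint used for exact solutions in \cite{DMKM}.

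This paper has two aims. The first is to replace \eqref{sum} by
\begin{equation}\label{main}
\tilde\Phi(\lambda)=\Phi(\lambda)-\int_\Sigma\tilde\Phi(\mu)\,\rho(\mu)\,\Omega\big(\Phi(\bar\mu),\Phi(\lambda)\big)\,d\mu ,
\end{equation}
where $\rho$ is computed from initial data, and to prove that this transformation is never singular and connects \emph{any} two bounded smooth solutions. The second is to solve the Cauchy problem on the backgrounds of \cite{LZG}. The proofs work for all signs, but they are designed for the mixed case, in which we know of no earlier global existence theorem on general plane-wave backgrounds.

Several tools are borrowed. The use of Weyl functions on an unbounded contour to construct a flow is due to Kotani \cite{Kotani}, and the normalization at a finite point follows \cite{BM}. Equations of the type \eqref{main} occur in Yurko's method of spectral mappings \cite{Yurko}, and Rybkin \cite{Rybkin} introduced a continuous binary DT for the KdV equation. The main new ingredients are Lemmas \ref{half} and \ref{vanish}.

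In section \ref{sec2} we prove the vanishing lemma, global existence (Theorem \ref{cauchy}) and the validity of the transformation (Theorem \ref{uniform}). In section \ref{sec3} we recover \eqref{sum}, treat plane waves and multi-dark solitons, and show that the condition on the signs is sharp.

\section{The AKNS system and the continuous binary Darboux transformation}\label{sec2}

We first attach a Weyl function to the initial value. We then show that the associated factorization problem is always solvable, and finally rewrite it as a binary DT.

\subsection{The AKNS system and its Weyl function}

We allow $\q$ to be an $N\times d$ matrix; the $N$-component system is $d=1$. Equation \eqref{nls} is the compatibility condition of
\begin{equation}\label{lax}
\Phi_x=\ii(\lambda\sigma_3+Q)\Phi,\qquad
\Phi_t=\Big(\ii\lambda^2\sigma_3+\ii\lambda Q-\tfrac{\ii}{2}\sigma_3Q^2+\tfrac12\sigma_3Q_x\Big)\Phi,
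\end{equation}
where
\[
Q=\begin{bmatrix}0&-\q^\dag S\\ \q&0\end{bmatrix},\qquad \sigma_3=\diag(I_d,-I_N),\qquad \Lambda=\diag(I_d,-S).
\]
A block off-diagonal matrix $Q$ has this form exactly when $Q\Lambda$ is Hermitian. We write $F^\sharp(\lambda)=F(\bar\lambda)^\dag$ and split rows into blocks $f=(f^{(1)},f^{(2)})$ of lengths $d$ and $N$. Matrices carry the operator norm.

Let $\mathcal B$ be the space of smooth functions of $x$ that are bounded together with each derivative. A \emph{bounded solution} is a smooth solution on $\R^2$ that is bounded, together with each derivative, on every strip $|t|\le t_0$. A \emph{box} is a set
\[
\mathcal K=\{\q_0:\ \|\partial_x^j\q_0\|_\infty\le b_j\ \text{for all } j\ge0\}
\]
with the topology of locally uniform convergence. It is translation invariant and, by the Arzel\`a--Ascoli theorem, compact. Convergence in $\mathcal K$ implies locally uniform convergence of all derivatives. Put $b=\max(1,b_0,b_1,b_2)$.

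With $\eta=\mathrm{Im}\,\lambda$, define
\[
D_r=\{\lambda:\ |\lambda||\eta|<r\},\qquad E_r=\mathbb C\setminus D_r,\qquad
\vartheta=\lambda x+\lambda^2t,\qquad \Theta=\ee^{\ii\vartheta\sigma_3}.
\]
The region $D_r$ lies between two Lipschitz graphs that approach the real axis at infinity. On $D_r$ we have $|\mathrm{Im}\,\vartheta|\le\sqrt r\,|x|+2r|t|$, so $\Theta^{\pm1}$ is bounded there. On $E_r$ we have $|\lambda|\ge\sqrt r$.

\begin{lem}\label{weyl}
Let $\q_0\in\mathcal K$ and $\lambda\in E_{16b^2}$. The Riccati equation
\begin{equation}\label{ric}
m_x+2\ii\lambda m=\ii\q_0+\ii m\q_0^\dag Sm
\end{equation}
has exactly one $N\times d$ solution on $\R$ with $\|m\|_\infty\le b/|\lambda|$. For fixed $x$ it is continuous in $(\q_0,\lambda)$ and holomorphic in the interior of $E_{16b^2}$. As $\lambda\to\infty$,
\[
m\sim\sum_{j\ge1}m_j(x)\lambda^{-j},\qquad m_1=\q_0/2,
\]
uniformly in $x$ and $\q_0$. The $m_j$ are differential polynomials in $\q_0,\q_0^\dag$ and are the same in both half-planes.
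\end{lem}
\textbf{Proof:}
On bounded continuous functions, $\mathcal G=(\partial_x+2\ii\lambda)^{-1}$ is convolution with a kernel of $L^1$ norm $1/(2|\eta|)$. Bounded solutions of \eqref{ric} are the fixed points of
\[
m\mapsto\frac{\q_0}{2\lambda}+\frac{\ii\q_{0,x}}{4\lambda^2}+\mathcal G\Big(-\frac{\ii\q_{0,xx}}{4\lambda^2}+\ii m\q_0^\dag Sm\Big).
\]
If $\|m\|_\infty\le b/|\lambda|$, the image has norm at most
\[
\frac b{|\lambda|}\Big(\frac12+\frac1{16}+\frac{1/4+b^2}{32b^2}\Big)<\frac b{|\lambda|}.
\]
The Lipschitz constant on this ball is at most $b^2/(|\lambda||\eta|)\le1/16$. Thus the iterates converge uniformly. Each iterate is holomorphic in $\lambda$ and, by dominated convergence, continuous in $(\q_0,\lambda)$.

Define $2\ii m_{j+1}=-m_{j,x}+\ii\sum_{i+l=j}m_i\q_0^\dag Sm_l$ for $j\geq1$. For large $\lambda$ the sum of the first $k$ terms lies in the ball and solves \eqref{ric} up to $O(\lambda^{-k})$. It therefore differs from $m$ by $O(|\lambda|^{-k}/|\eta|)=O(\lambda^{1-k})$. Since $k$ is arbitrary, the expansion follows. $\square$

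Put
\[
n=m^\sharp S,\qquad K(x)=\begin{bmatrix}I&n\\ m&I\end{bmatrix}\sim I+\sum_{j\geq1}K_j(x)\lambda^{-j}.
\]
When the argument $x$ is omitted below, $K$ and $n$ are taken at $x=0$. We have $\|K(x)-I\|\le1/4$. Since $K^\sharp\Lambda K=\diag(I-nm,\,Smn-S)$,
\begin{equation}\label{sym}
K^{-1}\Lambda(K^\sharp)^{-1}\ \text{ is block diagonal and equals }\ \Lambda+O(\lambda^{-2}).
\end{equation}

Let $\Phi_0(y)$ solve the first equation of \eqref{lax} with potential $\q_0$ and $\Phi_0(0)=I$. Equation \eqref{ric} and its conjugate give
\begin{equation}\label{split}
\Phi_0(y)K=K(y)\Delta(y)\ee^{\ii\lambda y\sigma_3},\qquad
\Delta_y=\ii\,\diag\big(-\q_0^\dag Sm(y),\ \q_0n(y)\big)\Delta,\quad\Delta(0)=I.
\end{equation}
Thus $\Delta$ is block diagonal, tends to $I$ as $\lambda\to\infty$ for fixed $y$, and satisfies
\begin{equation}\label{delta}
\|\Delta(y)^{\pm1}\|\le \ee^{b^2|y|/|\lambda|}\le \ee^{|\eta y|/16}.
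\end{equation}
Also $\Phi_0(y)\ee^{-\ii\lambda y\sigma_3}\to I$ as $\lambda\to\infty$ in any horizontal strip, locally uniformly in $y$. Indeed, the gauge $I+K_1(y)/\lambda$ changes the coefficient matrix to $\ii\lambda\sigma_3+O(1/\lambda)$.

\subsection{A vanishing lemma for mixed signs}

Fix $R>16b^2$. For given $(x,t)$ we seek an entire matrix function $\Phi(\lambda)$ such that, as $\lambda\to\infty$,
\begin{equation}\label{F}
\Phi K\Theta^{-1}\to I\ \text{ in }E_R,\qquad \Phi\Theta^{-1}\to I\ \text{ in }D_R .
\end{equation}
This problem does not depend on $R$, because $K\to I$ and $\Theta^{\pm1}$ is bounded on each $D_r$.

We turn it into a $\bar\partial$-problem, as in the dressing method \cite{ZM}. Take an integer $k\ge8$. Let $\chi$ be a smooth cutoff function of $|\lambda||\eta|$, equal to $0$ on $D_R$ and to $1$ on $E_{2R}$. Set
\[
\hat K=\chi K+(1-\chi)\Big(I+\omega(\lambda)\sum_{j=1}^kK_j\lambda^{-j}\Big),\qquad
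W=\Theta\hat K^{-1}(\bar\partial\hat K)\Theta^{-1}.
\]
Here the cutoff $\omega$ equals $1$ near infinity and vanishes on a disc so large that $\|\hat K-I\|\le1/4$ for all $\q_0\in\mathcal K$. Since $\nabla\chi=O(\lambda)$, Lemma \ref{weyl} shows that $W$ is supported in $\overline{D_{2R}}$ and is $O(\lambda^{-k})$. By Liouville's theorem and Weyl's lemma, $\Phi$ solves \eqref{F} if and only if $X=\Phi\hat K\Theta^{-1}$ is a bounded continuous solution of
\begin{equation}\label{dbar}
X=I+\mathcal CX,\qquad \mathcal CX(\lambda)=\frac1\pi\iint_{\mathbb C}\frac{X(\mu)W(\mu)}{\lambda-\mu}\,d^2\mu .
\end{equation}
The operator $\mathcal C$ maps the unit ball of bounded continuous functions to an equicontinuous, uniformly decaying family, so it is compact. Expanding the Cauchy kernel gives
\begin{equation}\label{expand}
\mathcal CX=X_1\lambda^{-1}+X_2\lambda^{-2}+O(\lambda^{-3}),\qquad X_j=\frac1\pi\iint\mu^{j-1}XW\,d^2\mu .
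\end{equation}

Let $\Sigma_+$ and $\Sigma_-$ be the upper and lower boundary curves of $D_{2R}$, oriented from left to right, and let $\Sigma=\Sigma_--\Sigma_+$. Integrals over $\Sigma$ are limits of integrals over $\Sigma\cap\{|\lambda|\le L\}$. The next lemma shows that the indefinite form $\Lambda$ is nonnegative on the functions that we need.

\begin{lem}\label{half}
Let $g$ be an entire row function and $h=gK$. Suppose that $g=O(1/\lambda)$ on $\overline{D_{2R}}$ and $h^{(2)}=O(1/\lambda)$ on $E_{2R}$. Put
\[
\hat g(s)=\frac1{2\pi}\int_\R g(\lambda)\ee^{\ii\lambda s}d\lambda,\qquad J_\pm=\int_{\pm s>0}\hat g\Lambda\hat g^\dag\,ds,
\]
with the Fourier transform taken in $L^2$. For each sign, $J_\pm\ge0$, and $J_\pm=0$ implies $\int_{\Sigma_\pm}g^{(1)}n\,d\lambda=0$.
\end{lem}
\textbf{Proof:}
Consider $J_+$. For $\epsilon>0$ let $\omega_\epsilon=(1-\ii\epsilon\lambda)^{-2}$, so that $|\omega_\epsilon|\le1$ for $\eta\ge0$. Define
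\[
G(y,\lambda)=\omega_\epsilon\,\ee^{-\ii\lambda y}g\,\Phi_0(y)^{-1},\qquad u(y,s)=\hat G(y,s).
\]
Between $\R$ and $\Sigma_+$ we have $G=O(\lambda^{-3})$, locally uniformly in $y$. Hence $y\mapsto u(y,\cdot)$ is $C^1$ with values in $H^1$. The equation $G_y=-\ii G\big(\lambda(I+\sigma_3)+Q_0\big)$ becomes
\begin{equation}\label{transport}
u^{(1)}_y=-2u^{(1)}_s-\ii u^{(2)}\q_0,\qquad u^{(2)}_y=\ii u^{(1)}\q_0^\dag S .
\end{equation}
In the derivative of $u\Lambda u^\dag$ the terms containing $\q_0$ cancel, and we obtain $(u\Lambda u^\dag)_y=-2(|u^{(1)}|^2)_s$. Therefore
\begin{equation}\label{mono}
J_\epsilon(y)=\int_0^\infty u\Lambda u^\dag\,ds\qquad\text{satisfies}\qquad J_\epsilon'(y)=2|u^{(1)}(y,0)|^2 .
\end{equation}

Next we let $y\to-\infty$. For $s\ge0$, move the Fourier integral from $\R$ to $\Sigma_+$. There, by \eqref{split},
\[
G=\omega_\epsilon\big(\ee^{-2\ii\lambda y}h^{(1)},\,h^{(2)}\big)\Delta(y)^{-1}K(y)^{-1}.
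\]
The part containing $h^{(2)}$ is holomorphic and $O(\lambda^{-3})$ above $\Sigma_+$, so it contributes nothing. Hence
\[
u(y,s)=\frac1{2\pi}\int_{\Sigma_+}G_*\,\ee^{\ii\lambda s}d\lambda,\qquad
G_*=\omega_\epsilon\big(\ee^{-2\ii\lambda y}h^{(1)},\,0\big)\Delta(y)^{-1}K(y)^{-1}.
\]
The second block of $G_*K(y)$ is zero, that is, $G_*^{(2)}=-G_*^{(1)}n(y)$. With \eqref{delta} this gives, on $\Sigma_+$ and for $y\le0$,
\[
|G_*|\le C\ee^{\eta y}|\lambda|^{-1},\qquad |G_*^{(2)}|\le C\ee^{\eta y}|\lambda|^{-2},
\]
where $C$ is independent of $y$ and $\epsilon$.

Arc length on the Lipschitz graph $\Sigma_+$ is a Carleson measure. By Carleson's embedding theorem \cite{Garnett}, the map $v\mapsto\int_0^\infty v(s)\ee^{\ii\lambda s}ds$ is bounded from $L^2(0,\infty)$ to $L^2(\Sigma_+)$. By duality, $\|u(y,\cdot)\|_{L^2(0,\infty)}\le C\|G_*\|_{L^2(\Sigma_+)}$. Dominated convergence now yields
\[
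\|u(y,\cdot)\|_{L^2(0,\infty)}+|u^{(2)}(y,0)|\le\delta(y),\qquad \lim_{y\to-\infty}\delta(y)=0,
\]
with $\delta$ independent of $\epsilon$. Integrating \eqref{mono}, and then the second equation of \eqref{transport} at $s=0$, we find
\[
J_\epsilon(0)=2\int_{-\infty}^0|u^{(1)}(y,0)|^2dy\ge0,\qquad
|u^{(2)}(0,0)|\le\delta(y)+b\sqrt{|y|J_\epsilon(0)/2}.
\]
Since $g^{(2)}=h^{(2)}-g^{(1)}n$, we also have $2\pi u^{(2)}(0,0)=-\int_{\Sigma_+}\omega_\epsilon g^{(1)}n\,d\lambda$, and $g^{(1)}n=O(\lambda^{-2})$ on $\Sigma_+$. As $\epsilon\to0$, Plancherel's theorem gives $J_\epsilon(0)\to J_+$. Thus $J_+\ge0$ and
\[
\frac1{2\pi}\Big|\int_{\Sigma_+}g^{(1)}n\,d\lambda\Big|\le\delta(y)+b\sqrt{|y|J_+/2}\qquad(y\le0).
\]
If $J_+=0$, let $y\to-\infty$.

For $J_-$ use $(1+\ii\epsilon\lambda)^{-2}$, $s\le0$, the curve $\Sigma_-$ and $y\to+\infty$. The sign in \eqref{mono} is reversed, so that $J_\epsilon(0)=2\int_0^\infty|u^{(1)}(y,0)|^2dy$. The other steps are unchanged. $\square$

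\begin{lem}\label{vanish}
For every $S$, every $\q_0\in\mathcal K$ and every $(x,t)\in\R^2$, the operator $I-\mathcal C$ is invertible. Hence \eqref{F} has exactly one solution.
\end{lem}
\textbf{Proof:}
By the Fredholm alternative it suffices to show that the finite-dimensional space of rows with $f=\mathcal Cf$ is zero. Such a row has the form $f=f_1/\lambda+O(\lambda^{-2})$. The function $g=\ee^{\ii\vartheta}f\Theta\hat K^{-1}$ is entire and is $O(1/\lambda)$ on $\overline{D_{2R}}$. On $E_{2R}$,
\[
gK=\big(\ee^{2\ii\vartheta}f^{(1)},\,f^{(2)}\big).
\]
So Lemma \ref{half} applies to $g$, whatever the values of $x$ and $t$.

The entire function $g\Lambda g^\sharp$ is $O(\lambda^{-2})$ on $D_{2R}$. By \eqref{sym} it equals $f(\Lambda+O(\lambda^{-2}))f^\sharp$ on $E_{2R}$. It therefore vanishes identically, and this has two consequences:
\[
f_1\Lambda f_1^\dag=0,\qquad J_++J_-=\frac1{2\pi}\int_\R g\Lambda g^\dag\,d\lambda=0.
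\]
Lemma \ref{half} gives $J_+=J_-=0$ and $\int_\Sigma g^{(1)}n\,d\lambda=0$. Closing $\Sigma$ across the thin ends of $D_{2R}$ gives $\int_\Sigma g^{(2)}d\lambda=0$. Deforming $\Sigma$ outwards to circular arcs gives
\[
2\pi\ii f_1^{(2)}=\int_\Sigma f^{(2)}d\lambda=\int_\Sigma\big(g^{(1)}n+g^{(2)}\big)d\lambda=0.
\]
Then $|f_1^{(1)}|^2=f_1\Lambda f_1^\dag=0$, so $f_1=0$.

It follows that $\lambda f$ is bounded and $\lambda f=f_1+\mathcal C(\lambda f)=\mathcal C(\lambda f)$. Thus multiplication by $\lambda$ preserves the finite-dimensional kernel. It has no eigenvector among continuous functions, so the kernel is zero. $\square$

\subsection{The Cauchy problem}

\begin{thm}\label{cauchy}
For every $S$ and every $\q_0\in\mathcal B$, equation \eqref{nls} has exactly one bounded solution with $\q(\cdot,0)=\q_0$. It is given by $Q=[X_1,\sigma_3]$. The solution of \eqref{F} is the fundamental matrix of \eqref{lax} with $\Phi(0,0)=I$. For each box $\mathcal K$, the solution and all its derivatives are continuous functions of $(\q_0,x,t)\in\mathcal K\times\R^2$.
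\end{thm}
\textbf{Proof:}
\emph{Smoothness.} Each $x$- or $t$-derivative of $W$ costs at most two powers of $\lambda$. If $k\ge2j+8$, Lemma \ref{weyl} shows that $W$ is $C^j$ in $(x,t)$ for the norm $\sup(1+|\lambda|)^6|W|$, with derivatives continuous in $(\q_0,x,t)$. By Lemma \ref{vanish} the same is true of $(I-\mathcal C)^{-1}$, $X$, $X_1$ and $X_2$, and \eqref{expand} may be differentiated $j$ times. On $E_{2R}$ the function $X=\Phi K\Theta^{-1}$ does not depend on $k$. So $Q=[X_1,\sigma_3]$ is smooth and has the stated continuity.

\emph{The equation.} By Liouville's theorem $\det\Phi=\det\Theta$, and by \eqref{sym} also
\begin{equation}\label{unit}
\Phi\Lambda\Phi^\sharp=\Lambda .
\end{equation}
Let $P=X\sigma_3X^{-1}=\sigma_3+Q/\lambda+P_2/\lambda^2+O(\lambda^{-3})$. The functions $\Phi_x\Phi^{-1}=X_xX^{-1}+\ii\lambda P$ and $\Phi_t\Phi^{-1}=X_tX^{-1}+\ii\lambda^2P$ are entire. Hence they equal $\ii(\lambda\sigma_3+Q)$ and $\ii(\lambda^2\sigma_3+\lambda Q+P_2)$. The identities $P^2=I$ and $P_x=\ii[\lambda\sigma_3+Q,P]$ give
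\[
P_2=-\tfrac12\sigma_3Q^2-\tfrac{\ii}2\sigma_3Q_x,
\]
so $\Phi$ solves \eqref{lax}. The $x$-derivative of \eqref{unit} shows that $Q\Lambda$ is Hermitian. Thus $\q$ solves \eqref{nls}.

\emph{Initial value and bounds.} At $x=t=0$ the solution of \eqref{F} is $I$. Let $\Phi^y$ and $\q^y$ belong to the datum $\q_0(\cdot+y)$. By \eqref{split} and the behavior of $\Phi_0$ in horizontal strips, $\Phi^y(x,t)\Phi_0(y)$ solves \eqref{F} for $\q_0$ at $(x+y,t)$. By uniqueness,
\[
\Phi(y,0)=\Phi_0(y),\qquad \q(x+y,t)=\q^y(x,t).
\]
The first identity gives $\q(\cdot,0)=\q_0$. By the second, any derivative of $\q$ on $|t|\le t_0$ is bounded by the maximum of a continuous function on the compact set $\mathcal K\times\{0\}\times[-t_0,t_0]$.

\emph{Uniqueness.} The difference of two bounded solutions satisfies
\begin{equation}\label{diff}
\ii w_t+\tfrac12w_{xx}=\mathcal L w,
\end{equation}
where $\mathcal L$ is pointwise and real-linear, with coefficients in $\mathcal B$ locally uniformly in $t$. Let $\mathcal S^j=\{v:\ x^\alpha\partial_x^\beta v\in L^2,\ \alpha+\beta\le j\}$, with dual $\mathcal S^{-j}$. Both $\mathcal L$ and the free Schr\"odinger group are bounded on $\mathcal S^{\pm j}$, locally uniformly in $t$. Since $\mathcal S^1\subset L^1$, we have $L^\infty\subset\mathcal S^{-1}$. Duhamel's formula and Gronwall's inequality in $\mathcal S^{-1}$ show that $w(\cdot,0)=0$ implies $w=0$. $\square$

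\subsection{The uniform transformation with an arbitrary seed}

For solutions $\Phi_1$ and $\Phi$ of \eqref{lax} at $\lambda_1$ and $\lambda$, the potential used in \cite{LZG} is
\begin{equation}\label{omega}
\Omega(\Phi_1,\Phi)=\frac{\Phi_1^\dag\Lambda\Phi}{\ii(\lambda-\bar\lambda_1)},\qquad
d\Omega=\Phi_1^\dag\Lambda\sigma_3\Phi\,dx+\Phi_1^\dag\Lambda\big((\lambda+\bar\lambda_1)\sigma_3+Q\big)\Phi\,dt.
\end{equation}

Let the seed $\q$ be any bounded solution, with fundamental matrix $\Phi$ normalized by $\Phi(0,0)=I$. Let $\tilde\q_0\in\mathcal B$ be arbitrary. Take a box containing $\q(\cdot,0)$ and $\tilde\q_0$, and let $K$ and $\tilde K$ be the corresponding matrices. Define
\begin{equation}\label{rho}
\Gamma=\tilde KHK^{-1},\qquad \rho=\frac1{2\pi}(I-\Gamma)\Lambda .
\end{equation}
One may always take $H=I$. More generally, $H$ may be any block diagonal matrix holomorphic on $E_R$ with $H=I+H_1/\lambda+O(\lambda^{-2})$. The density $\rho$ is independent of $x$ and $t$.

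\begin{thm}\label{uniform}
For every $(x,t)\in\R^2$, equation \eqref{main}, imposed for $\lambda\in D_{2R}$, has exactly one solution $\tilde\Phi$ that is entire and bounded on each $D_r$. The transformation between fields
\begin{equation}\label{field}
\tilde Q=Q-\ii\Big[\sigma_3,\ \int_\Sigma\tilde\Phi(\mu)\rho(\mu)\Phi(\bar\mu)^\dag\Lambda\,d\mu\Big]
\end{equation}
gives the bounded solution of \eqref{nls} with initial value $\tilde\q_0$, and $\tilde\Phi$ is its normalized fundamental matrix. In particular, every bounded solution is obtained in this way from every other one.
\end{thm}
\textbf{Proof:}
Let $\tilde\q$, $\tilde\Phi$ and $\tilde X$ be given by Theorem \ref{cauchy}. Put $T_{\rm in}=\tilde\Phi\Phi^{-1}$ and $T=\tilde\Phi\Gamma\Phi^{-1}$. The function $T_{\rm in}$ is entire and equals $I+O(1/\lambda)$ on each $D_r$. On $E_{2R}$,
\[
T=\tilde XHX^{-1}=I+T_1/\lambda+O(\lambda^{-2}),\qquad T_1=\tilde X_1-X_1+H_1,
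\]
so $\tilde Q=Q-[\sigma_3,T_1]$. Apply Cauchy's theorem to $T_{\rm in}-I$ inside $\Sigma$ and to $T-I$ outside. This gives
\[
T_{\rm in}(\lambda)=I-\frac1{2\pi\ii}\int_\Sigma\frac{T-T_{\rm in}}{\mu-\lambda}\,d\mu\quad(\lambda\in D_{2R}),\qquad
T_1=\frac1{2\pi\ii}\int_\Sigma(T-T_{\rm in})\,d\mu .
\]
By \eqref{unit}, $T-T_{\rm in}=-2\pi\tilde\Phi\rho\,\Phi^\sharp\Lambda$. The first formula, multiplied on the right by $\Phi(\lambda)$, is \eqref{main}. The second gives \eqref{field}.

It remains to prove uniqueness. Let $\phi$ solve the homogeneous equation in the stated class, and put
\[
v=\phi(\Gamma-I)\Phi^{-1},\qquad Z_r(\lambda)=-\frac1{2\pi\ii}\int_{\partial D_r}\frac{v(\mu)}{\mu-\lambda}\,d\mu .
\]
Here $v=O(1/\mu)$ on $\overline{D_{4R}}\cap E_R$. The equation says that $\phi\Phi^{-1}=Z_{2R}$ in $D_{2R}$. Moving the contour and using the identity theorem, we get
\[
\phi\Phi^{-1}=Z_{4R}\ \text{ in }D_{4R},\qquad \phi\Gamma\Phi^{-1}=Z_{2R}\ \text{ outside }\overline{D_{2R}}.
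\]
At distance at least $c/|\lambda|$ from its contour, each integral is $O(|\lambda|^{-1}\log|\lambda|)$. This applies to $Z_{4R}$ in $D_{3R}$ and to $Z_{2R}$ in $E_{3R}$. Hence $\phi\Theta^{-1}\to0$ in $D_{3R}$, and $\phi\tilde K\Theta^{-1}=\phi\Gamma\Phi^{-1}XH^{-1}\to0$ in $E_{3R}$. So $\tilde\Phi+\phi$ also solves \eqref{F} for $\tilde\q_0$, and Lemma \ref{vanish} gives $\phi=0$. $\square$

\section{Finite transformations and multi-dark solitons}\label{sec3}

We now apply these results to the transformations and solutions of \cite{LZG}.

\subsection{Reduction to the $\nu$-fold binary DT}

We recall the finite transformation \cite{LZG,SSR}. Let $Y=(\Phi_1,\dots,\Phi_\nu)$ consist of vector solutions of \eqref{lax} at $\lambda_1,\dots,\lambda_\nu$. Put $A=\diag(\lambda_j)$ and $M_{jk}=\Omega(\Phi_j,\Phi_k)$. When $\lambda_k=\bar\lambda_j$, one requires $\Phi_j^\dag\Lambda\Phi_k=0$ and takes for $M_{jk}$ a primitive of $d\Omega$, keeping $M$ Hermitian. Define
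\begin{equation}\label{finite}
T=I+\ii YM^{-1}(\lambda-A^\dag)^{-1}Y^\dag\Lambda,\qquad Q[\nu]=Q-\ii[\sigma_3,YM^{-1}Y^\dag\Lambda].
\end{equation}
Wherever $\det M\ne0$, the function $\Phi[\nu]=T\Phi$ solves \eqref{lax} with potential $Q[\nu]$. The next theorem shows that regularity has to be checked at one time only.

\begin{thm}\label{reduce}
Let $\q$ be any bounded solution. Suppose that $\det M(x,0)\neq0$ for all $x$ and that $\tilde\q_0=\q[\nu](\cdot,0)\in\mathcal B$. Then $\det M\ne0$ on $\R^2$, and $\q[\nu]$ is a bounded solution. The matrix $\Gamma=T(0,0;\lambda)$ has the form \eqref{rho}, and with this choice Theorem \ref{uniform} gives $\tilde\Phi\Gamma=\Phi[\nu]$ and $\tilde Q=Q[\nu]$.
\end{thm}
\textbf{Proof:}
Enlarge $R$ so that all $\lambda_j\in D_R$. Expand $T=\sum_{j\ge0}T_j\lambda^{-j}$. At $t=0$,
\[
T_{j,x}=\ii[\sigma_3,T_{j+1}]+\ii Q[\nu]T_j-\ii T_jQ .
\]
These relations give the off-diagonal part of $T_{j+1}$ in terms of $T_j$, and then its diagonal part by one integration. By induction, all $T_j$ and their derivatives grow at most polynomially in $x$. The same holds for $T(x,0;\lambda)$, because $\prod_j(\lambda-\bar\lambda_j)\,T$ is a polynomial in $\lambda$ whose coefficients are linear combinations of the $T_j$.

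Put $H=\tilde K^{-1}\Gamma K$. From $T(x,0)=\tilde\Phi_0\Gamma\Phi_0^{-1}$ and \eqref{split},
\[
\tilde K(x)^{-1}T(x,0)K(x)=\tilde\Delta(x)\,\ee^{\ii\lambda x\sigma_3}H\ee^{-\ii\lambda x\sigma_3}\Delta(x)^{-1}.
\]
By \eqref{delta}, a nonzero off-diagonal block of $H$ would make the right side grow at least like $\ee^{15|\eta x|/8}$ at one end. So $H$ is block diagonal, and $\Gamma$ has the form \eqref{rho}.

Let $U$ be the component of $\{\det M\ne0\}$ containing the origin. On $U$ the matrix $T\Phi\Gamma^{-1}$ solves a Lax pair polynomial in $\lambda$ and equals $I$ at the origin. Hence it is entire in $\lambda$. Since $T\to I$ and $\Gamma^{-1}\tilde K=KH^{-1}$, it solves \eqref{F} for $\tilde\q_0$. Thus $T=\tilde\Phi\Gamma\Phi^{-1}$ on $U$, where $\tilde\Phi$ is defined on all of $\R^2$. In particular, $T_1$ and $T_2$ are bounded on bounded subsets of $U$. By \eqref{omega},
\[
d\log|\det M|=-\ii\,\mathrm{tr}(T_1\sigma_3)\,dx+\big(2\,\mathrm{Im}\,\mathrm{tr}(T_2\sigma_3)-\ii\,\mathrm{tr}(T_1Q)\big)dt .
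\]
So $\det M$ cannot have a first zero on any ray from the origin, and $U=\R^2$. $\square$

Here $\rho$ is rational, and the integrals in \eqref{main} and \eqref{field} are sums of residues at the points $\bar\lambda_j$. Thus \eqref{sum} is the rational case of \eqref{main}.

\subsection{Plane waves and perturbed multi-dark solitons}

Let $d=1$. Take the seed
\[
q_l=c_l\,\ee^{\ii(a_lx-(a_l^2/2+\kappa)t)},\qquad c_l\ge0,\quad a_l\in\R,\quad \kappa=\sum_ls_lc_l^2 .
\]
Its Lax pair has the solutions
\[
\Phi_p=\varphi_p\Big(1,\frac{q_1}{p+a_1},\dots,\frac{q_N}{p+a_N}\Big)^T,\qquad
\varphi_p=\ee^{\ii(px+p^2t/2+\kappa t-\vartheta)},\qquad
2\lambda=2\lambda(p)=p+\sum_l\frac{s_lc_l^2}{p+a_l}.
\]
For large $\lambda$ the Weyl function at $x=0$ has components $c_l/(p+a_l)$, where $p\sim2\lambda$. So all the quantities in \eqref{main} that belong to the seed are explicit. Moreover,
\[
\Omega(\Phi_p,\Phi_{p'})=\frac{2\bar\varphi_p\varphi_{p'}}{\ii(p'-\bar p)}.
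\]
Choose distinct $p_j$ with $\mathrm{Im}\,p_j>0$ and $\lambda(p_j)\in\R$, and add constants $-2/\gamma_j<0$ to the diagonal of $M$. Expanding \eqref{finite} in principal minors gives the multi-dark solitons of \cite{LZG}:
\begin{equation}\label{dark}
q_l[\nu]=q_l\,\frac{\sum_{\mathcal J}w_{\mathcal J}\prod_{j\in\mathcal J}\frac{\bar p_j+a_l}{p_j+a_l}}{\sum_{\mathcal J}w_{\mathcal J}},\qquad
w_{\mathcal J}=\det\Big(\frac{\ii}{p_k-\bar p_j}\Big)_{j,k\in\mathcal J}\ \prod_{j\in\mathcal J}\gamma_j\ee^{-2\,\mathrm{Im}\,p_j\,(x+t\,\mathrm{Re}\,p_j)} .
\end{equation}
The sums run over subsets of $\{1,\dots,\nu\}$. The determinants are Gram determinants, so $w_{\mathcal J}>0$. Hence \eqref{dark} is a bounded solution with $|q_l[\nu]|\le c_l$, and it may itself serve as a seed.

\begin{thm}\label{bc}
Let $\q$ be a bounded solution, for example a plane wave or a multi-dark soliton. Let $\tilde\q$ be the global solution \eqref{field} with initial value $\tilde\q_0\in\mathcal B$.
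\begin{enumerate}
\item If $\tilde\q-\q\to0$ as $x\to+\infty$ at $t=0$, then this holds uniformly on every bounded time interval. The same is true at $-\infty$.
\item If $\tilde\q-\q$ is a Schwartz function at $t=0$, then it is one for all $t$.
\end{enumerate}
\end{thm}
\textbf{Proof:}
The translates $\tilde\q_0(\cdot+y)$ and $\q(\cdot+y,0)$ lie in one box $\mathcal K$, and their distance in $\mathcal K$ tends to zero as $y\to+\infty$. By Theorem \ref{cauchy}, the solution is uniformly continuous on $\mathcal K\times\{0\}\times[-t_0,t_0]$. This proves the first claim.

For the second, regard \eqref{diff} as a linear equation with known coefficients. Duhamel iteration solves it in every $\mathcal S^j$. By uniqueness in $\mathcal S^{-1}$, that solution is $\tilde\q-\q$. $\square$

Theorems \ref{uniform} and \ref{bc} solve the Cauchy problem with general plane-wave boundary conditions. The two ends may have different amplitudes and wavenumbers, since the first claim applies to each end separately. The perturbation may have any size.

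Global existence could not have been deduced from stability of the solitons, as the next proposition shows. For the linear instability of two-component plane waves see \cite{DLS}, and for the breathers used in the proof see \cite{LZ}.

\begin{prop}
Let $N\ge2$, let all $c_l>0$ and let the $a_l$ be distinct. For any signs there is $\delta>0$ with the following property. Every solution \eqref{dark} has compactly supported initial perturbations, arbitrarily small in any given $C^k$ norm, for which $|\tilde q_l(x,t)|>c_l+\delta$ for some $l$, $x$ and $t>0$.
\end{prop}
\textbf{Proof:}
Let $N_\pm$ be the number of signs $s_l=\pm1$. For large $\zeta$, the roots of $2\lambda(p)=\zeta$ are $p=\zeta+O(1/\zeta)$ and $p=-a_l+s_lc_l^2/\zeta+O(\zeta^{-2})$. Take $L$ large and then $\beta>0$ small. The half-plane $\mathrm{Im}\,p>\beta$ contains $1+N_-$ roots for $\zeta=\ii L$ and $N_+$ roots for $\zeta=-\ii L$. One of these numbers is at least two, so $\lambda(p)$ is not injective there.

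A function holomorphic in a Jordan domain, continuous on its closure and injective on its boundary is injective. Apply this on the Riemann sphere to $1/(\lambda(p)-\lambda_*)$, with $\lambda_*$ far in the lower half-plane. We obtain $p_1\ne p_2$ with $\mathrm{Im}\,p_1=\mathrm{Im}\,p_2=\beta$ and $\lambda(p_1)=\lambda(p_2)$.

The one-fold DT with $\Phi_{p_1}+\Phi_{p_2}$ gives a solution $\mathbf z$ with
\[
z_l=q_l\,\frac{\sum_{j,k}\tau_{jk}\frac{\bar p_j+a_l}{p_k+a_l}}{\sum_{j,k}\tau_{jk}},\qquad
\tau_{jk}=\frac{\ii\,\bar\varphi_{p_j}\varphi_{p_k}}{p_k-\bar p_j}.
\]
The denominator is a positive definite form in $(\varphi_{p_1},\varphi_{p_2})$, so $\mathbf z$ is a bounded solution. The ratio $z_l/q_l$ has period $\ell=2\pi/|p_1-p_2|$ in $x$. As $t\to\pm\infty$ it tends, with all derivatives, to the two different unimodular constants $(\bar p_j+a_l)/(p_j+a_l)$.

The mean of $|z_l|^2$ over a period is conserved, and so equals $c_l^2$. If $|z_l|\le c_l$ held everywhere for all $l$, then $|z_l|\equiv c_l$. Each $z_l$ would solve a linear Schr\"odinger equation with constant potential $\kappa$. Its Fourier coefficients would have constant moduli, which would force $z_l/q_l$ to be constant. Hence $|z_l(x_*,t_*)|=c_l+2\delta$ for some $l$, some point and some $\delta>0$.

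After a time shift and constant phase rotations, $(\mathbf z-\q)(\cdot,0)$ is as small as we wish in $C^k$, and $t_*>0$. Let $\chi_0\in C_c^\infty$ equal $1$ near $0$, and add $\chi_0\big((x-j\ell)/\sqrt j\big)(\mathbf z-\q)(x,0)$ to $\q[\nu](x,0)$. These data lie in one box. Since $\q[\nu]-\q\to0$ at $+\infty$, their difference from $\mathbf z(\cdot,0)$, translated by $j\ell$, tends to zero locally uniformly as $j\to\infty$. By uniform continuity, the corresponding solutions satisfy $|\tilde q_l(x_*+j\ell,t_*)|\to c_l+2\delta$. $\square$

\subsection{The role of the signs}

The general Hermitian reduction of the block AKNS system is
\begin{equation}\label{gen}
\ii\q_t+\tfrac12\q_{xx}-\q S'\q^\dag S\q=0,
\end{equation}
where $S'$ is a second diagonal sign matrix, of size $d$. Lemmas \ref{half} and \ref{vanish} use the positivity of the first block of $\Lambda$. This hypothesis is the exact limit of the result.

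\begin{prop}
Equation \eqref{gen} has a bounded solution for every initial value in $\mathcal B$ if and only if $S$ or $S'$ is definite.
\end{prop}
\textbf{Proof:}
If $S'=\pm I$, absorb the sign into $S$ and apply Theorem \ref{cauchy}. If $S=\pm I$, first transpose the equation.

If both are indefinite, restrict $\q$ to a $2\times2$ block on which both remain indefinite. After constant unitary changes of basis, $S=S'=\left[\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right]$. For $\q=\diag(u,\bar v)$ we get the unreduced system of \cite{AKNS},
\[
\ii u_t+\tfrac12u_{xx}=u^2v,\qquad -\ii v_t+\tfrac12v_{xx}=v^2u .
\]
It has the soliton
\[
u=\frac{3\ee^{2x+2\ii t}}{1+\ee^{3x+3\ii t/2}},\qquad v=-\frac{3\ee^{x-\ii t/2}}{1+\ee^{3x+3\ii t/2}} .
\]
This is a Schwartz function for $|t|<2\pi/3$ and blows up at $(0,2\pi/3)$. The uniqueness argument of Theorem \ref{cauchy} applies to \eqref{gen} on every shorter time interval. So no bounded solution has this initial value. $\square$

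\subsection{Conclusion}

The uniform DT of the $N$-component NLS equations extends to a transformation that acts transitively on bounded smooth solutions, for every choice of signs. It reduces the Cauchy problem to a Riccati equation at $t=0$ and one linear integral equation, which is always uniquely solvable. This gives an inverse spectral solution of the initial value problem raised in \cite{LZG}. Eigenvalues, spectral singularities and unstable bands need no separate treatment, since only the Weyl function on $\Sigma$ enters.

Three questions are not settled here. Our bounds come from compactness and give no growth rate in $t$. We have not characterized the functions that occur as Weyl functions. Finally, the long-time behavior of a perturbed multi-dark soliton with different wavenumbers remains to be described.

\end{document}
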